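\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
\newcommand{\Cas}{\mathcal C}\newcommand{\W}{\mathcal W}\newcommand{\Lie}{\mathcal L}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\e}{\epsilon}
\newcommand{\di}{\mathrm d}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\U}{\mathrm U}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}[pro]{Theorem}
\newtheorem{lema}[pro]{Lemma}
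\newtheorem{coro}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[pro]{Definition}
\newtheorem{rema}[pro]{Remark}
\numberwithin{equation}{section}

\title[Inhomogeneous Einstein metrics on symmetric spaces]{Inhomogeneous Einstein metrics on symmetric spaces of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct inhomogeneous Einstein metrics in each of the seven infinite families of compact symmetric spaces of type I. For large $N$, the spaces $\SU(N)/\SO(N)$, $\SU(N)/\Sp(N/2)$, $\SO(N)/\U(N/2)$, $\Sp(N)/\U(N)$, and the real, complex and quaternionic Grassmannians of rank comparable to $N$, carry at least $\frac13N^{2/3}$ such metrics, pairwise non-homothetic. Their bi-Lipschitz distance to the symmetric metric tends to zero as $N\to\infty$. None of them is K\"ahler, even when the symmetric metric is. They are obtained by balancing the second order obstruction to Einstein deformation against the third order one.

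\noindent 2020 {\it Mathematics Subject Classification}: Primary 53C25; Secondary 53C35, 32Q20, 58D27.

\noindent{\it Keywords}: Einstein deformation, third order obstruction, symmetric space, K\"ahler-Einstein metric, trace polynomial.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(M^n,g)$ be a simply connected irreducible symmetric space of compact type, with Einstein constant $E>0$. We ask whether $M$ carries other Einstein metrics, and whether the deformation theory of $g$ can be used to find them.

That theory goes back to Koiso \cite{K80,K82}. He showed that infinitesimal Einstein deformations exist only on $\SU(N)$, $\SU(N)/\SO(N)$, $\SU(N)/\Sp(N/2)$, the complex Grassmannians and $\mathrm E_6/\mathrm F_4$. The second order obstruction was computed in \cite{BHMW,NS,HSS1,HSS2}. On the three families of quotients of $\SU(N)$ the deformations are parametrised by $X\in\mathfrak{su}(N)$, and the obstruction vanishes exactly when $X^2$ is a multiple of the identity. Nagy \cite{N} has recently made the third order Einstein equation explicit. He solved it for negative K\"ahler-Einstein metrics, conjectured that all their Einstein deformations are K\"ahler, and proposed the Grassmannians as a further application. Third order obstructions also appear in the work of Li and Zhang \cite{LZ} on Ricci shrinkers.

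In these papers the obstructions serve to exclude Einstein metrics. Here they are used to produce them. We consider the spaces
\begin{equation}\label{list}
\frac{\SU(N)}{\SO(N)},\quad \frac{\SU(N)}{\Sp(N/2)},\quad \frac{\SO(N)}{\U(N/2)},\quad \frac{\Sp(N)}{\U(N)},\quad \Gr_q(\F^N),
\end{equation}
where $\F=\R,\C,\mathbb H$ and real planes are oriented. Up to finitely many spaces these are all the irreducible compact symmetric spaces of type I, that is, those which are not Lie groups. The isometry algebra $\fg$ is $\mathfrak{so}(N)$, $\mathfrak{su}(N)$ or $\mathfrak{sp}(N)$. Let $\fh_\ell\subset\fg$ consist of the block diagonal matrices with blocks of sizes $\ell$ and $N-\ell$. Put $w=q(N-q)/N^2$ for the Grassmannians and $w=\frac14$ otherwise.

\begin{teo}\label{main}
For every $\kappa>0$ there are constants $N_0,C$ with the following property. Let $(M^n,g)$ be one of the spaces \eqref{list} with $N\ge N_0$, and with $\kappa N\le q\le N/2$ if it is a Grassmannian. Let $\ell$ be an integer such that
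$$\e:=\tfrac{2\ell-N}{N}\in[N^{-1/3},2N^{-1/3}].$$
Then $M$ carries a metric $\hat g$ with $\ric^{\hat g}=E\hat g$ for which the following hold
\begin{itemize}
\item[(i)] we have $(1-CN^{-1/3})g\le\hat g\le(1+CN^{-1/3})g$
\item[(ii)] the algebra of Killing fields of $\hat g$ is $\fh_\ell$; in particular $\hat g$ is not homogeneous, and different values of $\ell$ give non-homothetic metrics
\item[(iii)] as $N\to\infty$,
$$\Big(\frac{\vol\hat g}{\vol g}\Big)^{2/n}=1-\frac{4w^2\e^4}{3(2-5w)^3}\,(1+o(1))$$
\item[(iv)] $\hat g$ is not K\"ahler with respect to any complex structure.
\end{itemize}
\end{teo}

\begin{coro}
Fix $\kappa>0$ and $m\in\mathbb N$. With finitely many exceptions, every simply connected irreducible compact symmetric space of type I with $(\operatorname{rank}M)^2\ge\kappa\dim M$ carries at least $m$ pairwise non-homothetic inhomogeneous Einstein metrics.
\end{coro}

\begin{rema}
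\begin{itemize}
\item[(i)] Non-symmetric Einstein metrics are known on Lie groups \cite{J,DZ} and on many spaces of rank one \cite{J,Z,Bo,CP}. For type I and higher rank, the homogeneous examples live on $\SU(N)/\Sp(N/2)$, $\SO(N)/\U(N/2)$ and a few real Grassmannians of rank two or three; see Kerr \cite{Ke}. We know of no earlier non-symmetric Einstein metric in large rank on the other five families, and of no inhomogeneous one in large rank on any of the seven.
\item[(ii)] Near a negative K\"ahler-Einstein metric with unobstructed complex structure, all Einstein metrics are K\"ahler \cite{K83,DWW}; the conjecture in \cite{N} concerns the removal of that assumption. Theorem \ref{main} applies to $\Gr_q(\C^N)$, $\SO(N)/\U(N/2)$ and $\Sp(N)/\U(N)$, whose complex structures are rigid. So in positive curvature there are K\"ahler-Einstein metrics and non-K\"ahler Einstein metrics at arbitrarily small bi-Lipschitz distance, the dimension being allowed to grow.
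\end{itemize}
\end{rema}

\subsection{Key ideas and outline of proofs}
The matrix $X_0=\operatorname{diag}(1_\ell,-1_{N-\ell})$ determines a trace free and divergence free tensor $h_1$. For $\fg=\mathfrak{su}(N)$ this is one of Koiso's deformations, in the explicit form due to Gasqui and Goldschmidt (see \cite{GG,HSS2}). In the other cases it solves the linearised Einstein equation up to a relative error $O(N^{-1})$.

In section \ref{formal} we solve the Einstein equation along $g+th_1+\dots$ to any finite order, up to one scalar obstruction $\sigma(t)$. We find
$$\sigma(t)=O(N^{-1})\,t+2w\e(1+o(1))\,t^2-\big(w(2-5w)+o(1)\big)t^3+O(t^4).$$
The quadratic term is small because $X_0$ is almost trace free. The cubic term, which is the third order obstruction, stays away from zero. Hence $\sigma$ has a simple zero near $2\e/(2-5w)$.

The difficulty is that the small parameter is tied to the dimension. We deal with this in two steps.
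\begin{itemize}
\item[$\bullet$] All Taylor coefficients are trace polynomials. In section \ref{trace} we bound them uniformly in $N$, and evaluate their integrals, by counting cycles. This is the planar expansion of 't Hooft \cite{tH}; see \cite{DHK} for its use with the Laplacian of a classical group. It yields metrics which are Einstein up to an arbitrarily high power of $N^{-1}$.
\item[$\bullet$] In section \ref{exact} we invert the linearised equation at such a metric, losing only a fixed power of $N$. The main tool is Wang's dimension free Harnack inequality \cite{W}.
\end{itemize}
Parts (ii)--(iv) of Theorem \ref{main} are proved in section \ref{last}.

\subsection{Concluding remarks}
The proof gives no explicit value for $N_0$, and it does not cover Grassmannians with $q/N\to0$. By (iii), the metric $\hat g$ is not joined to $g$ by a curve of Einstein metrics. So the theorem does not decide whether a positive K\"ahler-Einstein metric can have a continuous non-K\"ahler Einstein deformation.

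\section{Preliminaries}
Integrals are taken with respect to the Riemannian measure of total mass one. We write $|\cdot|$ for the usual tensor norm, $|\cdot|_{op}$ for operator norms and $\|\cdot\|$ for $L^2$-norms. Constants in $O(\cdot)$ may depend on $\kappa$ and on the order of the Taylor expansions, but not on $N,q,\ell$.

\subsection{The Einstein operator and Perelman's functional}
Put $\Phi(g')=\ric^{g'}-Eg'$. For any metric let $\beta=\delta+\frac12\di\tr$ and $\Delta_E=\Delta_L-2E$, where $\Delta_L$ is the Lichnerowicz Laplacian. Then \cite{Besse}
\begin{equation}\label{std}
\begin{gathered}
\Phi'(h)=\tfrac12\Delta_Eh-\delta^*\beta h,\qquad \beta\Phi=0,\\
2\beta\delta^*=\nabla^*\nabla-\Ric,\qquad \beta(\psi g)=\tfrac{n-2}{2}\di\psi .
\end{gathered}
\end{equation}
For $g'=g+h$ let $\phi=\frac12\log\det(1+h)$, and define, using the measure of $g$,
$$\W(h)=\frac1{En}\int\big(\mathrm{scal}^{g'}+|\di\phi|^2_{g'}+2E\phi\big).$$
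By Perelman's first variation formula \cite[\S1]{P},
\begin{equation}\label{dW}
\di\W_h(k)=-\frac1{En}\int\la\Phi(g')+\nabla^{g'}\di\phi,k\ra_{g'} .
\end{equation}
Let $\Gamma=\nabla^{g'}-\nabla$. Since $\Gamma^k_{ki}=\partial_i\phi$, we have $\ric^{g'}_{ij}+\nabla^{g'}_i\partial_j\phi=Eg_{ij}+\nabla_k\Gamma^k_{ij}-\Gamma^k_{il}\Gamma^l_{jk}$. Integration by parts gives $\int g'^{ij}\nabla_k\Gamma^k_{ij}=2\int g'^{ij}\Gamma^k_{il}\Gamma^l_{jk}$. Hence
\begin{equation}\label{W}
\W(h)=\frac1n\int\tr\big((1+h)^{-1}+\log(1+h)\big)+\frac1{En}\int\mathcal Q_{g'}(\nabla h,\nabla h).
\end{equation}
Here $\mathcal Q_{g'}(T,T')=\frac12T_{ijk}T'_{jik}-\frac14T_{ijk}T'_{ijk}$ in a $g'$-orthonormal frame.

\subsection{The matrix model}
Let $\F=\R,\C,\mathbb H$ according as $\fg=\mathfrak{so}(N),\mathfrak{su}(N),\mathfrak{sp}(N)$, and let $d=\dim_\R\F$. We view $M_N(\F)$ as a real $*$-algebra, with trace $\tau=\frac1N\operatorname{Re}\tr$ and inner product $\tau(ab^*)$. The Cartan involution is the restriction of a $*$-automorphism $\theta$:
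\begin{itemize}
\item[$\bullet$] $\theta(a)=SaS^{-1}$, with $S=\operatorname{diag}(1_{N-q},-1_q)$ for the Grassmannians, $S$ the standard real symplectic matrix $J_0$ for $\SO(N)/\U(N/2)$, and $S$ a unit imaginary quaternion for $\Sp(N)/\U(N)$
\item[$\bullet$] $\theta(a)=\bar a$ for $\SU(N)/\SO(N)$, and $\theta(a)=J_0\bar aJ_0^{-1}$ for $\SU(N)/\Sp(N/2)$; we call these the \emph{outer} cases.
\end{itemize}
Let $P=\frac12(1+S)$ for the Grassmannians and $P=\frac12$ otherwise. Put
$$Q=1-P,\qquad u=\tau(P),\qquad v=\tau(Q),\qquad\text{so that }w=uv.$$
We normalise $g$ to be the above inner product on $\fp=\{Y\in\fg:\theta Y=-Y\}$. The formula for the Killing form gives
$$E=\tfrac12N(dN+2d-4),\qquad n=2wE+O(N).$$
So both $E$ and $n$ are comparable to $N^2$.

Let $K$ be the group of all $*$-automorphisms which commute with $\theta$ and fix $P$. Let $G$ be generated by $K$ and $\exp\operatorname{ad}\fg$. If $\F=\C$ then $K$ contains complex conjugation. If $S$ is skew then $K$ contains an element sending $S$ to $-S$. The space $M$ is the universal cover of $G/K$, and until section \ref{last} we work on $G/K$.

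A tensor field is called \emph{invariant} if it is preserved by the stabiliser $H\subset G$ of $X_0$. The Lie algebra of $H$ is $\fh_\ell$. Invariant tensor fields of order $r$ are the same as $K$-equivariant maps to $\otimes^r\fp^*$ from
$$\mathcal O=G\cdot X_0=\{X:X=X^*,\ X^2=1,\ \tau(X)=\e\}.$$
The covariant derivative $\nabla_Y$ is then the derivative along $[X,Y]$. Write $X=A+Z$ with $\theta A=A$ and $\theta Z=-Z$. We have
\begin{equation}\label{AZ}
AZ=-ZA,\quad Z^2=1-A^2,\quad\nabla_YA=[Z,Y],\quad\nabla_YZ=[A,Y].
\end{equation}

By \cite{K80}, $\Delta_L=2E\,\Cas$, where $\Cas$ is the Casimir operator of the Killing form acting on functions on $\mathcal O$. Now $\mathcal O$ is a Grassmannian. By the Cartan-Helgason theorem \cite[Ch.~V]{He}, the eigenvalues of $\Cas$ are
\begin{equation}\label{spec}
\big(\tfrac d2N+d-2\big)^{-1}\sum_im_i\big(m_i+\tfrac d2N-1-d(i-1)\big),
\end{equation}
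where $m$ is a partition with at most $N-\ell$ parts. Polynomials of degree $\le j$ involve only partitions with $|m|\le j$. The number \eqref{spec} increases when a box is added to $m$, and equals $|m|+O(N^{-1})$ for fixed $m$. Thus the spectrum consists of $0$, of $\lambda=1+O(N^{-1})$, and of values $\ge2-O(N^{-1})$. The $\lambda$-eigenspace consists of the linear functions of $X-\e$, and we call the corresponding invariant tensors \emph{linear}.

\subsection{Contraction formulas}
A \emph{word} is a product of the letters $A,Z$, of variables $Y_i\in\fp$, of $S$ when it is defined, and of $i$ when $\F=\C$. Each letter is sent to plus or minus itself by $*$ and by $\theta$. The orthogonal projection $\pr B$ of a word $B$ to $\fp$ vanishes if $\theta B=B$. If $\theta B=-B$ it equals $\frac12(B-B^*)$, plus $\tau(iB)i$ in the outer cases. Let $\{e_a\}$ be an orthonormal basis of $\fp$; repeated indices are summed.

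\begin{lema}\label{contr}
For words $B,B'$ we have
\begin{align}
\tau(Be_a)\tau(B'e_a)&=-\tau(B'\pr B),\label{join}\\
e_aBe_a&=-\tfrac d4N^2\big(\mathsf c(B)-S\,\mathsf c(S^{-1}B)\big)+O(N)B^*+O(1)B.\label{cut}
\end{align}
Here $\mathsf c(B)=\tau(B)$, except that $\mathsf c(B)=\tau(B)-i\tau(iB)$ for $\F=\C$. The term with $S$ is absent in the outer cases, and the implied constants are absolute. If $B$ is a fixed polynomial in $A,Z,P$ then, in operator norm,
\begin{equation}\label{planar}
e_aBe_a=-E\big(\tau(QB)P+\tau(PB)Q\big)+O(N).
\end{equation}
\end{lema}
\begin{proof}
Equation \eqref{join} follows from $\tau(Be_a)=-\la B,e_a\ra$. Let $b$ run through an orthonormal basis of $M_N(\F)$. Then
$$e_a\otimes e_a=\tfrac14\sum(b-b^*-\theta b+\theta b^*)\otimes b,$$
minus $i\otimes i$ in the outer cases. Using elementary matrices one finds $\sum b^*Bb=dN^2\mathsf c(B)$ and $\sum bBb=(2-d)NB^*$. For $\F=\C$ one also finds $\sum\bar bBb=2NB^t$ and $\sum b^tBb=0$. This gives \eqref{cut}. A polynomial in $A,Z,P$ has the form $B_0+ZB_1$, where $B_0,B_1$ are Hermitian polynomials in $A,P$. So $\mathsf c(B)=\tau(B_0)$, and $\mathsf c(S^{-1}B)=\tau(S^{-1}B_0)$ vanishes when $S$ is skew. This gives \eqref{planar}.
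\end{proof}

Let $\varphi(x,y)$ be a polynomial, assumed symmetric unless $M$ is a Grassmannian. We use the same letter for the invariant symmetric tensor defined by
$$(x^iy^j)(Y,Y')=-2\tau(PA^iYA^jY').$$
Thus $1$ is the metric $g$. On a Grassmannian, $x$ and $y$ multiply the upper right block of $Y$ by the diagonal blocks of $A$, on the left and on the right. Put $f=\tau(PA)-u\e$. This function vanishes unless $M$ is a Grassmannian. In that case $\sup|f|$ is comparable to $1$, as one sees by choosing $X$ with $QX=Q$.

\begin{lema}\label{lin}
The linear functions are spanned by $f$, and the linear $1$-forms by $\di f$. The linear symmetric $2$-tensors are spanned by $fg$, $\nabla\di f$ and a trace free, divergence free tensor
$$h_1=v'x+u'y-\e+O(1)fg,\qquad u'+v'=1,\quad u'=u+O(N^{-1}).$$
\end{lema}
\begin{proof}
We count equivariant linear maps on $V=\{X=X^*,\ \tau(X)=0\}$. Under the identity component of $K$, and in the order of \eqref{list}, this space is
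$$S^2_0\oplus\Lambda^2,\quad\Lambda^2_0\oplus S^2,\quad\mathfrak{su}\oplus S^2,\quad\mathfrak{su}\oplus\Lambda^2,\quad\R\oplus V_{N-q}\oplus V_q\oplus\fp .$$
Here $V_j$ denotes the trace free Hermitian $j\times j$ matrices, and the last summand is always the $\theta$-odd one. In the first four cases $\fp$ is $S^2_0,\Lambda^2_0,\Lambda^2,S^2$. Each even summand occurs exactly once in $\Sym^2\fp$. The odd summand does not occur, since $\theta\in K$. The only maps to $\fp$ are $iA$ in the outer cases, $SZ$ for the Grassmannians, and in addition $iZ$ for the complex ones. Those containing $i$ do not commute with conjugation. This gives the dimensions.

Outside the Grassmannians take $h_1=\frac12(x+y)-\e$. Its trace and divergence are linear, hence zero. On a Grassmannian the tensors $x-\tau(PA)/u$ and $y-\tau(QA)/v$ are trace free. By \eqref{AZ} and \eqref{cut}, their divergences are $2Eu+O(N)$ and $-2Ev+O(N)$ times the form $Y\mapsto\tau(PYZ)$. A suitable combination is divergence free.
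\end{proof}

\section{Trace polynomials}\label{trace}
\subsection{Bounded tensors}
\begin{defi}
A \emph{monomial} of order $r$ is a product of traces $\tau(B)$ of words, in which each of $Y_1,\dots,Y_r$ occurs exactly once. Its \emph{degree} is the number of letters $A,Z$. An invariant tensor, depending on $N,q,\ell$, is \emph{bounded} if it is a combination of monomials of degree $O(1)$ whose coefficients have $\ell^1$-norm $O(1)$.
\end{defi}
The tensors $g$, $f$, $h_1$ and the curvature tensor $\pm\tau([Y_1,Y_2][Y_3,Y_4])$ are bounded. By \eqref{AZ}, so is the covariant derivative of a bounded tensor.

\begin{lema}\label{bdd}
The following hold
\begin{itemize}
\item[(i)] if a fixed number of bounded tensors is contracted along a connected graph with $\nu$ independent cycles, the result is $N^{2\nu}$ times a bounded tensor
\item[(ii)] a bounded tensor $T$ of order $r\ge1$ satisfies $|T|=O(N^{r-1})$; if its arguments are split into two non-empty groups, the resulting linear map satisfies $|T|_{op}=O(N^{r-2})$
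\item[(iii)] let $\chi$ be a fixed holomorphic function near the closed discs of radius $\frac14$ about the integers, real on the real axis; if $T$ is bounded then so is $\chi(\Cas)T$, with no increase in degree.
\end{itemize}
\end{lema}
\begin{proof}
(i) Contract the edges of a spanning tree first. Each of them joins two different traces, so by \eqref{join} it multiplies the $\ell^1$-norm by at most an absolute constant $C$. By \eqref{join} and \eqref{cut}, each remaining edge multiplies it by at most $CN^2$.

(ii) Monomials of order zero have absolute value at most $1$. So the first claim follows from (i). The graph of $\tr(T^*T)^m$ is connected, with $2m$ vertices and $rm$ edges. Hence $|T|_{op}^{2m}\le C^mN^{2(r-2)m+2}$ with $C$ independent of $m$. Let $m\to\infty$.

(iii) The operator $\Delta_L$ is built from $\nabla^2$ and the curvature with one cycle. So $\Cas$ preserves boundedness. In degree $\le j$ it has $O(1)$ distinct eigenvalues, each within $O(N^{-1})$ of one of $0,\dots,j$. Thus $\chi(\Cas)$ is a polynomial in $\Cas$ of degree $O(1)$. Its coefficients are $O(1)$ by Hermite's contour formula for the interpolating polynomial.
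\end{proof}

\subsection{Integrals for large $N$}
A bounded function has gradient $O(1)$. Since $2E\lambda$ is comparable to $N^2$, its variance is $O(N^{-2})$. So the integral of a product of traces is the product of the integrals, up to $O(N^{-1})$.

Let $c=\int\tau(PZ^2)$. Let $x,y,z$ be independent random variables with moments
$$\EE x^j=\tfrac1u\textstyle\int\tau(PA^j),\qquad \EE y^j=\tfrac1v\int\tau(QA^j),\qquad \EE z^j=\tfrac1c\int\tau(PZ^2A^j).$$

\begin{lema}\label{mom}
Up to errors $O(N^{-1})$ we have
$$\EE x=\e,\quad\EE x^2=u+v\e^2,\quad\EE(x-\e)^3=-2u^2\e,\quad\EE z=(v-u)\e .$$
Up to errors $O(\e^2)$ we have $c=w$, $\EE x^4=2u^2-u^3$ and $\EE z^2=w$. The moments of $y$ are obtained by exchanging $u$ and $v$.
\end{lema}
\begin{proof}
Write $\mu_j=\EE x^j$. The mean of $X$ is $\e$, so $\mu_1=\EE y=\e$. The divergence of the form $Y\mapsto\tau(PA^jYZ)$ is, up to sign,
$$\sum_{i+k=j-1}\tau(PA^i[Z,e_a]A^ke_aZ)+\tau(PA^je_a[A,e_a]).$$
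It has integral zero, so \eqref{planar} gives
$$v(\mu_{j+1}-\e\mu_j)=u\sum_{i+k=j-1}\mu_k(\mu_i-\mu_{i+2})+O(N^{-1}).$$
Take $j=1,2,3$ and use $\e^3=O(N^{-1})$. This gives the stated values of $\mu_2,\mu_4$, and $\mu_3=u(1+2v)\e+O(N^{-1})$. Finally $c=u(1-\mu_2)$ and $\EE z^j=(\mu_j-\mu_{j+2})/(1-\mu_2)$.
\end{proof}

Besides the tensors $\varphi(x,y)$ we need the symmetric endomorphism $\zeta(Y)=-ZYZ$. Composition of the $\varphi$'s is multiplication of polynomials, and $\zeta^2=(1-x^2)(1-y^2)$. In the outer cases the projection to $\fp$ adds terms with an extra trace. Here and below these terms produce fewer cycles, and are absorbed in the errors. By \eqref{planar}, up to $O(N^{-1})$,
\begin{equation}\label{tr2}
\tfrac1n\textstyle\int\tr\varphi=\EE\varphi,\qquad\tfrac1n\int\tr(\varphi\zeta)=0 .
\end{equation}
In particular $\|h_1\|^2=(w+o(1))n$ and $\|\zeta\|^2=(w+o(1))n$.

\begin{lema}\label{deg2}
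A bounded symmetric $2$-tensor of degree $\le2$ equals $\varphi(x,y)+\mu\zeta$ up to an error of $L^2$-norm $O(1)$. Here $\deg\varphi\le2$ and all coefficients are $O(1)$.
\end{lema}
\begin{proof}
Monomials with $Y,Y'$ in different traces have norm at most $1$. In the other monomials replace the scalar factors by their means; this costs $O(N^{-1})\cdot O(N)$. We are left with terms $\tau(\eta B_1YB_2Y')$, where $\eta\in\{1,S,i,iS\}$ and $B_1,B_2$ are words in $A,Z$. Averaging over $K$ removes the terms with $\eta$ skew. The others vanish unless $Z$ occurs an even number of times. Now use \eqref{AZ}, and note that $\tau(SZYZY')=0$ on a Grassmannian.
\end{proof}

To handle derivatives, associate $3$-tensors to polynomials in $x,y,z$ by
$$[x^iy^jz^k](Y_1,Y_2,Y_3)=2\tau(PA^iY_1ZA^kY_2A^jY_3).$$
For a triple $s=(s_1,s_2,s_3)$ of polynomials let
$$T_s(Y,Y',Y'')=[s_1](Y,Y',Y'')+[s_2](Y',Y,Y'')+[s_3](Y',Y'',Y)+(Y'\leftrightarrow Y'').$$
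Write $\psi^\vee(x,y,z)=\psi(y,x,-z)$. Unless $M$ is a Grassmannian we require $s_2=-s_1^\vee$ and $s_3=-s_3^\vee$; all triples used below satisfy this. For $\varphi(x,y)$ put
$$\varphi_1=\varphi(x,-z),\qquad\varphi_2=\varphi(z,y),\qquad\varphi_3=\varphi(x,y).$$

\begin{lema}\label{path}
The following hold
\begin{itemize}
\item[(i)] we have $\nabla\varphi=T_{s(\varphi)}$ and $\nabla\zeta=T_{s(\zeta)}$, where
$$s(\varphi)=\Big(\frac{\varphi_3-\varphi_2}{x-z},\frac{\varphi_1-\varphi_3}{y+z},0\Big),\qquad s(\zeta)=(0,0,y-x)$$
\item[(ii)] letting $\varphi$ act on the $i$-th argument of $[\psi]$ gives $[\varphi_i\psi]$
\item[(iii)] with $\mathsf q(s,s')=\frac12\sum s_i\sum s'_j-\sum s_is_i'$ we have
$$\tfrac1{En}\textstyle\int\mathcal Q_g(T_s,T_{s'})=c\,\EE\,\mathsf q(s,s')+O(N^{-1})$$
\item[(iv)] let $s$ be constant and let $\zeta$ act on $T_s$ as a derivation; in the pairing (iii) the result may be replaced by $T_{s'}$, where
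$$s'=(1-x^2)(s_1,s_3,s_2)+(1-y^2)(s_3,s_2,s_1).$$
\end{itemize}
\end{lema}
\begin{proof}
Parts (i) and (ii) follow from \eqref{AZ}, the Leibniz rule and $\tau(B)=\tau(B^*)$.

(iii) Pair $[\psi]$ with $[\psi']$, the arguments of the latter being permuted by $\pi$. After one contraction by \eqref{join} we have single traces containing two pairs of basis vectors. If the pairs interlace, the sum is $O(N^3)$ by \eqref{cut}. Otherwise its leading term is a product of three traces, which vanishes unless both letters $Z$ lie in the same one. This forces $\pi=\mathrm{id}$ or $\pi=(12)$.

For these $\pi$ write the two tensors as $2\tau(BY_3)$ and $2\tau(B'Y_3)$. Contracting $Y_3$ gives $2\tau(BB'^*)-2\tau(BB')$. On a Grassmannian $BB'=0$, and the first term interlaces for $\pi=(12)$. So only $\pi=\mathrm{id}$ contributes, and \eqref{planar} gives
$$\textstyle\int\la[\psi],[\psi']\ra=Enc\,\EE(\psi\psi')+O(N^3).$$
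In the other cases $\pi=\mathrm{id}$ gives half of this value. However $[\psi](Y_2,Y_1,Y_3)=-[\psi^\vee](Y_1,Y_2,Y_3)$ there, so the six terms of $T_s$ coincide in pairs and the total is the same. Thus, in units of $Enc$, the integrals of $(T_s)_{ijk}(T_{s'})_{ijk}$ and $(T_s)_{ijk}(T_{s'})_{jik}$ are $2\,\EE\sum s_is_i'$ and $\EE\sum_{i\ne j}s_is_j'$.

(iv) Taking adjoints under the trace gives
\begin{align*}
[1](\zeta Y_1,Y_2,Y_3)&=[1-x^2](Y_1,Y_3,Y_2),\\
[1](Y_1,\zeta Y_2,Y_3)&=[1-y^2](Y_3,Y_2,Y_1).
\end{align*}
The tensor $[1](Y_1,Y_2,\zeta Y_3)$ has a letter $Z$ between any two arguments. When it is paired with a bracket, the leading term contains the trace of a $\theta$-odd word and vanishes.
\end{proof}

\section{The formal deformation}\label{formal}
\subsection{Solution up to one obstruction}
\begin{lema}\label{solve}
The following hold
\begin{itemize}
\item[(i)] if $\omega$ is a bounded $1$-form, there is a bounded symmetric tensor $k$ with $\beta k=E\omega$
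\item[(ii)] let $R$ be a bounded symmetric tensor with $\beta R=0$, and $\psi$ a bounded function; then there are a bounded $h$ and a number $\sigma=O(1)$ such that $\Phi'(h)=E(R+\sigma h_1)$ and $\tr h-n\psi$ is constant.
\end{itemize}
The solutions have no larger degree than the data.
\end{lema}
\begin{proof}
By Lemma \ref{bdd}(iii), boundedness is preserved by the projection to linear tensors, by $(\Cas-1)^{-1}$ on their complement, and by $\Cas^{-1}$ on functions of mean zero.

(i) Write $\omega=a\,\di f+\omega'$, where $\omega'$ has no linear part and $a=0$ if $f=0$. The function $E^{-1}\delta(a\,\di f)=2\lambda af$ is bounded, so $a=O(1)$. By \eqref{std} we may take $k=\frac{2Ea}{n-2}fg+\delta^*(\Cas-1)^{-1}\omega'$.

(ii) The operator $\beta$ commutes with $\Cas$. If $f\ne0$, its kernel on the span of $fg$ and $\nabla\di f$ is the line through
$$E^{-1}\Phi'(fg)=(\lambda-1)fg-\tfrac{n-2}{2E}\nabla\di f .$$
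This tensor has trace $(1+o(1))nf$. So $R=-\sigma h_1+aE^{-1}\Phi'(fg)+R'$, where $R'$ has no linear part and $\beta R'=0$. Pairing with $h_1$ shows that $\sigma=O(1)$. The trace of the linear part shows that $a=O(1)$. By \eqref{std} the tensor $afg+(\Cas-1)^{-1}R'$ solves the first equation. Adding $\nabla\di\psi'$ preserves that equation and changes the trace by $-2E\Cas\psi'$. A bounded choice of $\psi'$ gives the second condition.
\end{proof}

As in \cite{N} we keep the volume form fixed, here up to a constant factor.

\begin{pro}\label{series}
For every $J\ge1$ there are polynomials
$$g_t=g+\sum_{j=1}^Jt^jh_j,\qquad k_t=h_1+\sum_{j=1}^{J-1}t^jk_j,\qquad\sigma(t)=\sum_{j=1}^J\sigma_jt^j$$
with bounded coefficients such that, as power series in $t$,
\begin{gather*}
\Phi(g_t)=E\sigma(t)k_t+O(t^{J+1}),\\
\di\log\det(g^{-1}g_t)=O(t^{J+1}),\qquad\beta^{g_t}k_t=O(t^J).
\end{gather*}
Moreover $\sigma_1=\lambda-1=O(N^{-1})$, and $h_2$ has degree $\le2$.
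\end{pro}
\begin{proof}
The case $J=1$ is Lemma \ref{lin}. Each term in the Taylor expansions of $\ric^{g_t}$, $\beta^{g_t}k_t$ and $\log\det(g^{-1}g_t)$ is a contraction along a connected graph with one cycle. After division by $N^2$, their Taylor coefficients are therefore bounded.

Assume the claim for $J-1$. By Lemma \ref{solve}(i) we may choose $k_{J-1}$ so that $\beta^{g_t}k_t=O(t^J)$. Then
$$\Phi(g_t)-E\sigma(t)k_t=-Et^JR+O(t^{J+1})$$
with $R$ bounded. Apply $\beta^{g_t}$. The Bianchi identity and $\sigma(0)=0$ give $\beta R=0$. Now Lemma \ref{solve}(ii) provides $h_J$ and $\sigma_J$, with $\psi$ chosen so as to satisfy the determinant condition. For $J=2$ all data have degree $\le2$.
\end{proof}

\subsection{Obstructions to second and third order}
From now on $J\ge4$. Write $\W(g_t-g)=1+\sum F_jt^j$. The $F_j$ are $O(1)$ by \eqref{W} and Lemma \ref{bdd}(i). By \eqref{dW},
\begin{equation}\label{Fs}
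\sum jF_jt^{j-1}=-\sigma(t)\cdot\tfrac1n\textstyle\int\la k_t,\dot g_t\ra_{g_t}+O(t^{J+1}).
\end{equation}
The last factor has coefficients $O(1)$ and constant term $w+o(1)$. In particular $F_1=0$ and $F_2=O(N^{-1})$.

\begin{pro}\label{coef}
We have
$$F_3=-\tfrac23w^2\e+O(N^{-1}),\qquad F_4=\tfrac14w^2(2-5w)+o(1).$$
\end{pro}
\begin{proof}
Let $\W_j$ be the part of \eqref{W} of degree $j$ in $h$. We also view $\W_2$ as a bilinear form. Let $\mathsf L$ be the differential of $\W_3$ at $h_1$. By \eqref{dW}, $\W_2(h_1,k)=O(N^{-1})$ for bounded $k$. So, up to $O(N^{-1})$,
$$F_3=\W_3(h_1),\qquad F_4=\W_4(h_1)+\mathsf L(h_2)+\W_2(h_2).$$
In each argument these expressions have the form $\frac1n\int\la\cdot,R\ra$ with $R$ bounded, after integration by parts. Errors of $L^2$-norm $O(1)$ therefore contribute $O(N^{-1})$. So we may replace $h_1$ by $\eta=vx+uy-\e$, and $h_2$ by the expression in Lemma \ref{deg2}. We record
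\begin{gather*}
s(\eta)=(v,-u,0),\qquad\mathsf q(s(\eta),s)=-\tfrac12\big(s_1-s_2+(u-v)s_3\big),\\
\eta_1+\eta_2+\eta_3=2vx+2uy+(v-u)z-3\e .
\end{gather*}
In particular $\mathsf q(s(\eta),s(\eta))=-\frac12$. By \eqref{W}, \eqref{tr2} and Lemma \ref{path}, the Taylor coefficients of $\W(t\eta)$ agree up to $O(N^{-1})$ with those of
$$\EE\Big(\frac1{1+t\eta}+\log(1+t\eta)\Big)-\frac c2\,\EE\,\frac{t^2}{(1+t\eta_1)(1+t\eta_2)(1+t\eta_3)} .$$
Lemma \ref{mom} gives $\EE\eta^3=-2w^2\e$ and $\EE\sum\eta_i=-4w\e$, up to $O(N^{-1})$. Hence
$$F_3=-\tfrac23\EE\eta^3+\tfrac c2\EE\textstyle\sum\eta_i+O(N^{-1})=-\tfrac23w^2\e+O(N^{-1}).$$

For $F_4$ we work modulo $o(1)$, so we may put $\e=0$ and $c=w$. Then $\EE\eta^4=2w^2+w^3$ and $\EE\sum_{i\le j}\eta_i\eta_j=4w-3w^2$. Thus
\begin{equation}\label{W4}
\W_4(h_1)=\tfrac34(2w^2+w^3)-\tfrac w2(4w-3w^2)=-\tfrac12w^2+\tfrac94w^3 .
\end{equation}
Since $\sigma_1$ and $F_3$ are $o(1)$, equation \eqref{Fs} gives $\sigma_2=o(1)$. The coefficient of $t^2$ in \eqref{dW} then shows that
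\begin{equation}\label{stat}
\mathsf L(k)+2\W_2(h_2,k)=o(1)\quad\text{for bounded }k .
\end{equation}
Odd moments are $o(1)$. So the part of $h_2$ which is linear in $x,y$ decouples from the rest and is annihilated by $\mathsf L$. By \eqref{stat} it contributes $o(1)$. There remains
$$k=a_0+a_1(x^2-u)+a_2(y^2-v)+a_3xy+a_4\zeta,$$
for which
$$s(k)=\big(a_1(x+z)+a_3y,\ -a_2(y-z)-a_3x,\ a_4(y-x)\big).$$
Put $r=ua_1+va_2$ and $b=a_1-a_2$. We have
\begin{align*}
\W_2(k)&=\tfrac12a_0^2+\tfrac w2(ua_1^2+va_2^2+a_3^2+a_4^2)+w\,\EE\,\mathsf q(s(k),s(k))\\
&=\tfrac12a_0^2-\tfrac12w^2b^2+w(a_3a_4-a_3r-a_4r).
\end{align*}
For a polynomial $\varphi$, with $s=s(\varphi)$,
$$\mathsf L(\varphi)=-2\,\EE(\eta^2\varphi)+\tfrac w2\,\EE\textstyle\sum\varphi_i+w\,\EE\big((s_1-s_2)\sum\eta_i\big).$$
This yields $\mathsf L(1)=-\frac w2$, $\mathsf L(xy)=0$ and
$$\mathsf L(x^2-u)=w^2-\tfrac12wu^2,\qquad\mathsf L(y^2-v)=w^2-\tfrac12wv^2 .$$
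In $\mathsf L(\zeta)$ the algebraic term vanishes by \eqref{tr2}. The term containing $\nabla\zeta$ vanishes because $\EE((y-x)\sum\eta_i)=0$. The remaining term comes from the inverse metrics in $\mathcal Q_{g'}$, and Lemma \ref{path}(iv) gives
$$\mathsf L(\zeta)=-w\,\mathsf q\big(s(\eta),\ v(v,0,-u)+u(0,-u,v)\big)=\tfrac w2-w^2 .$$
Altogether
$$\mathsf L(k)=-\tfrac w2a_0+\tfrac32w^2(v-u)b+(3w^2-\tfrac w2)r+(\tfrac w2-w^2)a_4 .$$
The function $\mathsf L+\W_2$ has a unique critical point. At this point $a_0=\frac w2$, $b=\frac32(v-u)$ and $r=a_4=w$. By \eqref{stat},
$$\mathsf L(h_2)+\W_2(h_2)=-\tfrac18w^2+\tfrac98w^2(1-4w)+w^3+o(1).$$
Adding \eqref{W4} proves the claim.
\end{proof}

\begin{coro}\label{root}
For large $N$ the polynomial $\sigma$ has a zero $t_0=\frac{2\e}{2-5w}(1+o(1))$ with $|\sigma'(t_0)|\ge N^{-1}$.
\end{coro}
\begin{proof}
By \eqref{Fs} and Proposition \ref{coef}, $\sigma_2=2w\e(1+o(1))$ and $\sigma_3=-w(2-5w)+o(1)$. Also $\sigma_1=o(\e^2)$. So the coefficients of $\e^{-3}\sigma(\e t)$ differ by $o(1)$ from those of $wt^2(2-(2-5w)t)$. Since $w\le\frac14$ and $w$ is bounded below, the non-zero root persists, and $|\sigma'(t_0)|$ is comparable to $\e^2$.
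\end{proof}

\section{Solving the Einstein equation}\label{exact}
We write $a\preceq b$ if $a\le N^Cb$ for all $N\ge N_0(J,\kappa)$, with an exponent $C$ which is \emph{independent of $J$}. Put $\gamma=g_{t_0}$, $k=k_{t_0}$ and $\varrho=N^{-J/3}$.

\subsection{The approximate solution}
By Lemma \ref{bdd}(ii) we have $|g_t-g|_{op}\le\frac12$ for complex $t$ in a disc whose radius is independent of $N$. On this disc any fixed number of derivatives of $g_t$ and $k_t$ is $\preceq1$. So the remainders in Proposition \ref{series} are holomorphic and $\preceq1$. Cauchy's estimates and $\sigma(t_0)=0$ give
\begin{equation}\label{approx}
\|\Phi(\gamma)\|_{C^2}+\|\Phi'_\gamma(\dot g_{t_0})-E\sigma'(t_0)k\|_{C^0}+\|\di\log\det(g^{-1}\gamma)\|_{C^0}\preceq\varrho .
\end{equation}
Let $\|T\|_{H^1}^2=\|T\|^2+E^{-1}\|\nabla T\|^2$, with dual norm $\|\cdot\|_{H^{-1}}$.

\begin{lema}\label{comp}
Let $J$ be large and let $\|g'-\gamma\|_{C^2}\le N^{-10}$. The following hold
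\begin{itemize}
\item[(i)] $|g'-g|_{op}=O(\e)$ and $|\nabla g'|_{op}=O(\e\sqrt E)$, and the normalised measures of $g'$ and $g$ have ratio $1+O(\e)$
\item[(ii)] on tensors $T$ of order $\le2$ we have $|\nabla^{g'}T-\nabla T|=O(\e\sqrt E)|T|$, and the curvature terms in $\Delta_L^{g'}$ and $\Delta_L^g$ differ by $O(\e E)$ in operator norm; both are at most $C_0E$, with $C_0$ absolute
\item[(iii)] on such tensors the $L^2$-product and the bilinear forms of $E^{-1}\nabla^*\nabla$ and $E^{-1}\Delta_L$ change by $O(\e)$ on $H^1\times H^1$ when $g$ is replaced by $g'$.
\end{itemize}
\end{lema}
\begin{proof}
Apply Lemma \ref{bdd}(ii) to $h_j$, $\nabla h_j$, $\nabla^2h_j$ and the curvature of $g$. The terms of the curvature of $g'$ which are quadratic in $\nabla g'$ act as compositions of two of the maps estimated there. The claim on measures follows from \eqref{approx} and Myers' bound on the diameter. Part (iii) follows from (i) and (ii).
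\end{proof}

\subsection{The gauge fixed equation}
In the rest of this section operators refer to $\gamma$ unless indicated otherwise, and all tensors are invariant. On the Grassmannians the usual Bianchi gauge is almost degenerate, because $\lambda$ is close to $1$. We correct it by two terms of rank one. Let $\Pi$ be the $L^2$-projection onto $\R f$, and define
\begin{align*}
\mathbf b(h)&=\beta h-\di\,\Pi\tr h,\\
\Psi(h)&=\Phi(\gamma+h)+\delta^*_{\gamma+h}\mathbf b(h)+\tfrac2{n-2}\big(\Pi\delta\mathbf b(h)\big)(\gamma+h).
\end{align*}
With $g'=\gamma+h$, the identities \eqref{std} give
\begin{equation}\label{B}
\beta^{g'}\Psi(h)=\mathcal B_{g'}\mathbf b(h),\qquad\mathcal B_{g'}=\tfrac12(\nabla^*\nabla-\Ric)^{g'}+\di\,\Pi\delta .
\end{equation}
The linearisation of $\Psi$ at $0$ is
\begin{equation}\label{L}
Lh=\tfrac12\Delta_Eh-\nabla\di\,\Pi\tr h+\tfrac2{n-2}\big(\Pi\delta\mathbf b(h)\big)\gamma .
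\end{equation}

\begin{lema}\label{inv}
Let $g'$ be invariant and as in Lemma \ref{comp}. Then $E^{-1}\mathcal B_{g'}$ on $1$-forms, and $E^{-1}(\frac12\Delta-E+\Delta\Pi)$ on functions, have inverses $H^{-1}\to H^1$ of norm $O(1)$.
\end{lema}
\begin{proof}
For the metric $g$ both operators equal $3\lambda-1$ on linear tensors, by Lemma \ref{lin}. On the complement they equal $\Cas-1$. So the claim holds for $g$ by \eqref{spec}. By Lemma \ref{comp} the bilinear forms change by $O(\e)$.
\end{proof}

\begin{pro}\label{L2}
If $J$ is large then $\|h\|_{H^1}\preceq\|Lh\|$.
\end{pro}
\begin{proof}
Let $\vartheta=\|Lh\|+\varrho\|h\|_{H^1}$. Linearising \eqref{B} and using \eqref{approx} gives $\|\mathcal B_\gamma\mathbf b(h)\|_{H^{-1}}\preceq\vartheta$. So $\|\mathbf b(h)\|_{H^1}\preceq\vartheta$ by Lemma \ref{inv}. The trace of \eqref{L} now gives $\|(\frac12\Delta-E+\Delta\Pi)\tr h\|\preceq\vartheta$, hence $\|\tr h\|_{H^1}\preceq\vartheta$. From the definition of $\mathbf b$ and from \eqref{L} we obtain
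\begin{equation}\label{tt}
\|\tr h\|+\|\delta h\|+\|\Delta_Eh\|\preceq\vartheta .
\end{equation}
By \eqref{std},
$$\la\Phi'_\gamma(\dot g_{t_0}),h\ra_{L^2}=\tfrac12\la\dot g_{t_0},\Delta_Eh\ra_{L^2}-\la\beta\dot g_{t_0},\delta h\ra_{L^2}.$$
Together with \eqref{approx} and Corollary \ref{root} this shows that $|\la h,k\ra_{L^2}|\preceq\vartheta$. By \eqref{tt} the same bound holds with $f\gamma$ or $\nabla^\gamma\di f$ in place of $k$.

On the other hand, for the metric $g$, Lemma \ref{lin} and \eqref{spec} give
$$\|h\|_{H^1}\le C\|E^{-1}\Delta_E^gh\|_{H^{-1}}+C\sum_T\frac{|\la h,T\ra_{L^2(g)}|}{\|T\|}.$$
Here $T$ runs through the non-zero tensors among $h_1$, $fg$, $\nabla^g\di f$. These are mutually orthogonal, except that the cosine of the angle between the last two is $O(N^{-1})$. They differ from $k$, $f\gamma$, $\nabla^\gamma\di f$ by relative $L^2$-errors $O(\e)$, and their norms are at least $N^{-1}$. By Lemma \ref{comp} it follows that
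$$\|h\|_{H^1}\le O(\e)\|h\|_{H^1}+N^C\big(\|Lh\|+\varrho\|h\|_{H^1}\big),$$
with $C$ independent of $J$. For large $J$ and $N$ the claim follows.
\end{proof}

H\"older norms are defined through components in normal coordinates of $\gamma$, on balls of radius $N^{-C}$ in the tangent spaces. No bound on the injectivity radius is needed. Any fixed number of derivatives of the curvature is $\preceq1$, hence the same holds for the metric coefficients in these coordinates.

\begin{pro}\label{schauder}
If $J$ is large then $L:C^{2,1/2}\to C^{0,1/2}$ is invertible on invariant tensors, and $\|L^{-1}\|\preceq1$.
\end{pro}
\begin{proof}
By \eqref{L}, Lemma \ref{comp}(ii) and Proposition \ref{L2},
$$\nabla^*\nabla h=\mathcal Rh+R,\qquad|\mathcal R|_{op}\le C_1E,\qquad\|R\|_{C^{0,1/2}}\preceq\|Lh\|_{C^{0,1/2}},$$
with $C_1$ absolute. Kato's inequality gives $\Delta|h|\le C_1E|h|+|R|$ in the weak sense. So for every $T>0$,
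$$|h|\le e^{C_1ET}\big(e^{-T\Delta}|h|+T\|R\|_{C^0}\big).$$
Wang's Harnack inequality \cite{W} states that if $\Ric\ge K_0>0$ then, for $\psi\ge0$ and any two points $p,p'$,
$$(e^{-T\Delta}\psi)^2(p)\le(e^{-T\Delta}\psi^2)(p')\,\exp\frac{K_0\operatorname{dist}(p,p')^2}{e^{2K_0T}-1}.$$
We take $K_0=E/2$ and $e^{ET}=n+1$. By Myers' theorem the exponent is at most $\pi^2$. Integrating over $p'$ gives $e^{-T\Delta}|h|\le e^{\pi^2/2}\|h\|$. Since $e^{C_1ET}=(n+1)^{C_1}$, we conclude that $\|h\|_{C^0}\preceq\|Lh\|_{C^{0,1/2}}$.

Next we have the Schauder estimate
$$\|h\|_{C^{2,1/2}}\preceq\|\nabla^*\nabla h\|_{C^{0,1/2}}+\|h\|_{C^0}.$$
Indeed, the constant in its usual proof is polynomial in $n$ and in the bounds for the coefficients. On $\R^n$ the Gaussian kernel gives
$$|\partial^je^{-T\Delta}\psi|\le Cn^{1/4}T^{1/4-j/2}[\psi]_{1/2}$$
for each partial derivative of order $j=2,3$. Integration in $T$ yields the estimate for the flat Laplacian, with constant $Cn^{1/4}$. One applies it to each component, with a radial cut-off on a ball of radius $N^{-C}$. Freezing the coefficients and interpolating cost fixed powers of $N$. One then takes the supremum over the centres of the balls, so no covering argument is involved.

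Interpolating once more to absorb $\mathcal Rh$, we get $\|h\|_{C^{2,1/2}}\preceq\|Lh\|_{C^{0,1/2}}$. Finally, $L$ is a compact perturbation of $\frac12\nabla^*\nabla+1$, so it has index zero.
\end{proof}

\begin{teo}\label{exist}
For large $J$ and $N$ there is an invariant metric $\hat g$ with $\ric^{\hat g}=E\hat g$ and $\|\hat g-\gamma\|_{C^2}\le N^{-10}$.
\end{teo}
\begin{proof}
The map $\Psi:C^{2,1/2}\to C^{0,1/2}$ has second derivative $\preceq1$ on a ball of radius $N^{-C}$. Also $\|\Psi(0)\|_{C^{0,1/2}}\preceq\varrho$ and $\|L^{-1}\|\preceq1$. None of the exponents depends on $J$, so we may now fix $J$ large compared with all of them. The contraction principle gives $h$ with $\Psi(h)=0$ and $\|h\|_{C^{2,1/2}}\preceq\varrho$. The equation is elliptic, so $h$ is smooth. By \eqref{B} and Lemma \ref{inv} we have $\mathbf b(h)=0$. Therefore $\Phi(\gamma+h)=0$.
\end{proof}

\section{Killing fields and volume}\label{last}
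We lift $\hat g$ to the simply connected space $M$. In this section operators and norms refer to $g$, and tensors need not be invariant.

\begin{lema}\label{korn}
If a vector field $\xi$ is $L^2$-orthogonal to $\fg$ then $\sqrt E\,\|\xi\|_{H^1}\le C\|\Lie_\xi g\|$.
\end{lema}
\begin{proof}
We may assume that $\Delta_L\xi=2E\mu\xi$, and that $\xi$ is a gradient or divergence free. Then $E\|\xi\|^2_{H^1}=2E\mu\|\xi\|^2$. Moreover $\frac12\|\Lie_\xi g\|^2$ equals $2E(2\mu-1)\|\xi\|^2$ in the first case and $2E(\mu-1)\|\xi\|^2$ in the second. This settles the case $\mu\ge\frac54$.

By Freudenthal's formula, for large $N$ the non-trivial irreducible representations with $\mu<\frac54$ are the standard one, its dual, and constituents of products of two of these. The standard representation is too small to contain a constituent of $\fp\otimes\C$. So $\mu=1+O(N^{-1})$, which settles the gradients.

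For divergence free $\xi\perp\fg$ we have $\mu>1$. This leaves $S^2_0\R^N$ for $\mathfrak{so}(N)$, and $S^2\C^N$ and its dual for $\mathfrak{su}(N)$. These contain a constituent of $\fp\otimes\C$ only for the real Grassmannians and for $\SU(N)/\SO(N)$. In those cases they contain it once, and they also contain a fixed vector of the isotropy group. So the corresponding vector fields are gradients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and part (i) follow from Theorem \ref{exist} and Lemma \ref{comp}.

(ii) Write $\fg=\fh_\ell\oplus\mathfrak m$. The $\fh_\ell$-module $\mathfrak m$ is irreducible. So for an invariant tensor $T$ and $\xi_0\in\mathfrak m$, Schur's lemma gives
$$\|\Lie_{\xi_0}T\|^2=\frac{2E|\xi_0|^2}{\dim\mathfrak m}\,\la\Cas T,T\ra_{L^2}.$$
Apply this to $h_1$ and to $T=\hat g-g-t_0h_1$, for which $\la\Cas T,T\ra_{L^2}=O(\e^4n)$. We find that $\Lie_{\xi_0}h_1\ne0$ for $\xi_0\neq0$, and that $\|\Lie_{\xi_0}T\|=O(\e^2)\|\Lie_{\xi_0}h_1\|$.

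Let $\xi$ be a Killing field of $\hat g$. After subtracting an element of $\fh_\ell$ we have $\xi=\xi_0+\xi'$ with $\xi_0\in\mathfrak m$ and $\xi'\perp\fg$. Then
$$\Lie_{\xi'}g+t_0\Lie_{\xi_0}h_1=-\Lie_{\xi'}(\hat g-g)-\Lie_{\xi_0}T .$$
The two terms on the left are orthogonal, since $\Lie_{\xi_0}h_1$ is divergence free. By Lemmas \ref{comp} and \ref{korn} the right hand side has norm $O(\e)(\|\Lie_{\xi'}g\|+t_0\|\Lie_{\xi_0}h_1\|)$. So both terms vanish, and $\xi=0$.

The algebra $\fh_\ell$ annihilates the non-constant function $\tau(A^2)$, so $\hat g$ is not homogeneous. Its dimension is strictly increasing in $\ell\ge N/2$, so the metrics are pairwise non-homothetic.

(iii) By \eqref{approx} and the definition of $\W$,
$$\W(\gamma-g)=1+\tfrac2n\log(\vol\hat g/\vol g)+O(N^{-2}).$$
On the other hand, Proposition \ref{coef}, Corollary \ref{root} and $F_2=O(N^{-1})$ give
\begin{align*}
\W(\gamma-g)-1&=-\tfrac23w^2\e\,t_0^3+\tfrac14w^2(2-5w)t_0^4+o(\e^4)\\
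&=-\frac{4w^2\e^4}{3(2-5w)^3}+o(\e^4).
\end{align*}

(iv) If $g$ is not Hermitian symmetric then $b_2(M)=0$ and there is nothing to prove. Otherwise $H^2(M,\mathbb Z)=\mathbb Z$, and the first Chern class of the symmetric complex structure is $r_0$ times a generator, with $r_0\in\{N-2,N,N+1\}$. Suppose that $\hat g$ is K\"ahler for a complex structure whose first Chern class is $r$ times that generator. Both Einstein constants equal $E$, so
$$(\vol\hat g/\vol g)^{2/n}=|r|/r_0 .$$
This number either equals $1$ or differs from $1$ by at least $1/(N+1)$. By (iii) the difference is non-zero and $O(N^{-4/3})$, a contradiction for large $N$.
\end{proof}

\end{document}
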